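\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{problem}{Problem}[section]

\newcommand{\ptree}{p_{\mathrm{tree}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.1em}

\title{Superlinear counterexamples for monochromatic tree partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1991, Erd\H{o}s, Gy\'arf\'as and Pyber conjectured that $r-1$ monochromatic trees always suffice to partition the vertices of an $r$-edge-coloured complete graph. Haxell and Kohayakawa proved that $r$ trees suffice when the graph is very large, and $r$ trees always suffice if they may overlap. We show that the conjecture fails by an unbounded factor: the number of trees needed in the worst case is $\Theta(r\log r)$. More generally, the worst case over graphs of independence number $\alpha$ is $\Theta(\alpha r\log r)$. Our counterexamples have fewer than $r^{3/2}$ vertices. They necessarily have polynomial order, as we also prove that $4r$ trees suffice for $K_n$ whenever $n\geq10^5r^7$.
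\end{abstract}

\section{Introduction}

A monochromatic tree partition of an edge-coloured graph $G$ is a
family of monochromatic trees such that every vertex of $G$ lies in
exactly one of them. A single vertex counts as a tree, and colours
may be repeated. Graphs are finite unless stated otherwise, and
logarithms are natural. For $r\geq2$, write $\ptree(r)$ for the
smallest $k$ such that every $r$-edge-coloured complete graph has a
monochromatic tree partition with at most $k$ trees. Define
$\ptree(r,\alpha)$ in the same way for graphs of independence number
at most $\alpha$, so that $\ptree(r)=\ptree(r,1)$. Since a graph or
its complement is connected, $\ptree(2)=1$, and an affine plane of
order $r-1$, when one exists, gives $\ptree(r)\geq r-1$. In 1991,
Erd\H{o}s, Gy\'arf\'as and Pyber proposed that nothing worse can
happen.

\begin{conjecture}[{\cite{EGP}}]\label{conj:complete}
For every $r\geq2$, $\ptree(r)\leq r-1$.
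\end{conjecture}

They verified the case $r=3$, and their theorem on cycle partitions
implies that $\ptree(r)=O(r^2\log r)$. Haxell and
Kohayakawa~\cite{HK} came within one tree of the conjecture for
large graphs: $r$ trees suffice for $K_n$ if $n\geq n_0(r)$. Their
threshold $n_0(r)$ exceeds $r!$, as does the improved threshold of
Bal and DeBiasio~\cite{BD}. For infinite complete graphs, $r$ trees
suffice by a theorem of Hajnal, Komj\'ath, Soukup and
Szalkai~\cite{HKSS}. Further results are surveyed
in~\cite{DKMS,Gsurvey}.

For general host graphs, Fujita, Furuya, Gy\'arf\'as and
T\'oth~\cite{FFGT} proved that $\ptree(2,\alpha)=\alpha$ and put
forward the following extension.

\begin{conjecture}[{\cite{FFGT}}]\label{conj:alpha}
For all $r\geq2$ and $\alpha\geq1$,
$\ptree(r,\alpha)\leq(r-1)\alpha$.
\end{conjecture}

A result of S\'ark\"ozy~\cite{Sarkozy} on cycles gives
$\ptree(r,\alpha)=O((\alpha r)^2\log(\alpha r))$. If the trees are
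allowed to overlap, Conjecture~\ref{conj:alpha} becomes Ryser's
conjecture (see~\cite{DKMS}), so a counterexample to the latter also
refutes the former. No such example can give a lower bound above
$\alpha r$, however, because the monochromatic stars centred on a
maximal independent set cover all vertices.

Recently, Li and Wang~\cite{LW} showed that partitions into
monochromatic paths can require $(1-o(1))r\log\log r$ paths, and Liu
and Wu~\cite{LiuWu} showed that four colours can already force five
paths. Both results hold for arbitrarily large complete graphs,
where $r$ trees suffice by~\cite{HK}. To our knowledge, no colouring
of a complete graph was known to need more than $r$ trees. This
leaves the following question.

\begin{problem}\label{prob}
Determine the order of growth of $\ptree(r)$ and $\ptree(r,\alpha)$.
In particular, is $\ptree(r)=O(r)$?
\end{problem}

Our first theorem answers the second part in the negative.

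\begin{theorem}\label{thm:lower}
For every sufficiently large $r$, there are $n<r^{3/2}$ and an
$r$-edge-colouring of $K_n$ in which every monochromatic tree
partition has more than $\frac1{500}r\log r$ trees.
\end{theorem}

Thus Conjecture~\ref{conj:complete} fails by a logarithmic factor,
and the theorem of Haxell and Kohayakawa is false without a lower
bound on $n$. Taking $\alpha$ disjoint copies of the colouring gives
$\ptree(r,\alpha)>\frac1{500}\alpha r\log r$ for large $r$. We prove
a matching upper bound.

\begin{theorem}\label{thm:upper}
For all $r\geq2$ and $\alpha\geq1$,
$\ptree(r,\alpha)\leq\alpha r(\log r+7)$.
\end{theorem}

Together with the trivial bound $\ptree(r,\alpha)\geq\alpha$, these
theorems show that
\[
 \ptree(r,\alpha)=\Theta(\alpha r\log r)
\]
with absolute implied constants, which solves Problem~\ref{prob}. We
also show that the logarithmic factor can occur only in complete
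graphs of polynomial order.

\begin{theorem}\label{thm:large}
If $r\geq2$ and $n\geq10^5r^7$, then every $r$-edge-coloured $K_n$
has a monochromatic tree partition with at most $4r$ trees.
\end{theorem}

We have not optimised the constants, and our construction says
nothing about small values such as $r=4$.

The idea behind Theorem~\ref{thm:lower} comes from Liu and
Wu~\cite{LiuWu}. They confine each path to a known component of a
blow-up, and choose the class sizes so that every small cover by
components asks too much of some class. In particular, a cover by
components through a common class fails because the paths compete
for the vertices of that class. In our colouring each tree with at
least three vertices uses up a vertex of the class that supports it,
and the classes have far fewer than $r$ vertices. This rules out the
cover by the $r$ components through a vertex. As in the bipartite
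example of~\cite{LiuWu} and in~\cite{LW}, a vertex is attached to
different classes in different colours, and we follow~\cite{LW} in
choosing these colours at random. The new ingredient, which rules out
all other small covers, is a tournament of large domination number
whose copies are shifted against one another by a symplectic form.

\section{The lower bound}\label{sec:lower}

\subsection{Construction}

Throughout this section, $q$ is a sufficiently large prime and
$\F=\F_q$. Put $U=\F^4\setminus\{0\}$ and
\[
 \langle u,v\rangle=u_1v_2-u_2v_1+u_3v_4-u_4v_3
 \qquad(u,v\in\F^4).
\]
Then $\langle v,u\rangle=-\langle u,v\rangle$, and for each $v\neq0$
the map $u\mapsto\langle u,v\rangle$ takes every value exactly $q^3$
times. We first fix some auxiliary sets. The choice of $H$ below is a
circulant version of Erd\H{o}s's argument~\cite{Erdos} for
tournaments without small dominating sets.

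\begin{lemma}\label{lem:sets}
There are sets $H\subseteq\F$ and $Z_u\subseteq[10q^3]$, $u\in U$,
such that
\begin{enumerate}
\item $H\cup(-H)=\F$;
\item no family of at most $\log q$ translates of $H$ covers $\F$;
\item $|Z_u\setminus Z_v|\geq2q^3$ for all distinct $u,v\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ consist of $0$ and one element of each pair $\{a,-a\}$ with
$a\neq0$, chosen uniformly and independently. Then (i) holds. Put
$j=\lfloor\log q\rfloor$ and fix $J\subseteq\F$ with $|J|=j$. If
$2\sigma\notin J+J$, then the elements $\sigma-\tau$, $\tau\in J$,
are nonzero and lie in distinct pairs, so $\sigma\notin J+H$ with
probability $2^{-j}\geq q^{-0.7}$. For a given $\sigma$, at most
$2j^2$ elements $\sigma'$ satisfy $\sigma'-\tau'=\pm(\sigma-\tau)$
for some $\tau,\tau'\in J$. We can therefore choose greedily at least
$(q-j^2)/(2j^2)\geq q/(3j^2)$ elements $\sigma$ with
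$2\sigma\notin J+J$ for which the events $\sigma\notin J+H$ depend on
disjoint sets of pairs. Hence $J+H=\F$ with probability at most
$\exp(-q^{0.3}/(3j^2))$. There are at most $q^j\leq\exp(\log^2q)$
choices of $J$, so some $H$ satisfies (ii).

Choose the sets $Z_u$ uniformly and independently. Then
$|Z_u\setminus Z_v|$ is binomial with mean $2.5q^3$, and (iii)
follows from Chernoff's inequality and a union bound over fewer than
$q^8$ pairs.
\end{proof}

Take disjoint \emph{cells} $V_{u,a}$, for $u\in U$ and $a\in\F$, each
with $q$ vertices. The \emph{class} $V_u=\bigcup_{a\in\F}V_{u,a}$ has
$q^2$ vertices, and we colour the complete graph on
$V=\bigcup_{u\in U}V_u$. We use $q^2$ \emph{internal colours}, and
$10q^4$ \emph{external colours} $(\tau,z)\in\F\times[10q^3]$. Colour
the edges inside each class properly with the internal colours. Each
internal colour then forms a matching.

For $y\in V_{v,b}$ and $u\in U\setminus\{v\}$, set
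\[
 \tau_y(u)=b+\langle u,v\rangle.
\]
Independently for each $y$, choose labels
$\phi_y(u)\in Z_u\setminus Z_v$ as follows. Go through the elements
$u\in U\setminus\{v\}$ in a fixed order, and choose $\phi_y(u)$
uniformly among the elements of $Z_u\setminus Z_v$ for which the pair
$(\tau_y(u),\phi_y(u))$ has not yet occurred for $y$. At most $q^3$
elements $u$ share a value of $\tau_y(u)$, so by
Lemma~\ref{lem:sets}(iii),
\begin{equation}\label{eq:options}
 \text{every label is chosen from at least $q^3$ options.}
\end{equation}

By a \emph{triple} we mean $(u,\tau,z)$ with $u\in U$, $\tau\in\F$
and $z\in Z_u$. The \emph{block} of this triple is the complete
bipartite graph between its \emph{centre} and its set of
\emph{leaves}, which are
\[
 S(u,\tau)=\bigcup_{a\in\tau+H}V_{u,a}
 \qquad\text{and}\qquad
 L(u,\tau,z)=\{y\in V\setminus V_u:
 (\tau_y(u),\phi_y(u))=(\tau,z)\},
\]
respectively. The block has colour $(\tau,z)$. Note that the triples
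and the centres do not depend on the labels.

Every edge between different classes lies in a block. Indeed, let
$x\in V_{u,a}$ and $y\in V_{v,b}$ with $u\neq v$. Then
\[
 a-\tau_y(u)=a-b-\langle u,v\rangle=-\bigl(b-\tau_x(v)\bigr).
\]
By Lemma~\ref{lem:sets}(i), either $a\in\tau_y(u)+H$ or
$b\in\tau_x(v)+H$. In the first case $xy$ lies in the block of
$(u,\tau_y(u),\phi_y(u))$, and in the second it lies in the block of
$(v,\tau_x(v),\phi_x(v))$. Give $xy$ the colour of a block containing
it. This defines a colouring of the complete graph on $q^2(q^4-1)$
vertices with at most $10q^4+q^2$ colours.

\subsection{Proof of Theorem~\ref{thm:lower}}

The first lemma is the source of the competition between trees.

\begin{lemma}\label{lem:support}
For every choice of labels, each monochromatic tree with at least
three vertices lies in the block of some triple $(u,\tau,z)$ and
contains a vertex of $V_u$.
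\end{lemma}

\begin{proof}
The tree has an external colour $(\tau,z)$, since the internal
colours form matchings. We check that the blocks of this colour are
vertex-disjoint. Their centres lie in distinct classes $V_u$, all
with $z\in Z_u$. Their leaves lie in classes $V_v$ with
$z\notin Z_v$, so no leaf belongs to one of these centres. Finally,
no vertex $y$ is a leaf of two of these blocks, because the pairs
$(\tau_y(u),\phi_y(u))$ are distinct.

Every edge of colour $(\tau,z)$ belongs to one of these blocks, so
the tree lies in a single block. Each of its edges has an end in the
centre of that block.
\end{proof}

The second lemma will show that the leaves of a few blocks cannot be
concentrated on a prescribed cell of each class.

\begin{lemma}\label{lem:mixing}
Let $I\subseteq U$, and let $\sigma_v\in\F$ for each $v\in I$. Every
function $g\colon\F^4\times\F\to\mathbb R$ satisfies
\[
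 \sum_{v\in I}\sum_{u\in\F^4}
 g\bigl(u,\sigma_v+\langle u,v\rangle\bigr)
 \leq\frac{|I|}{q}\sum_{u,\tau}g(u,\tau)
 +q^2\Bigl(|I|\sum_{u,\tau}g(u,\tau)^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $N(u,\tau)$ count the $v\in I$ with
$\sigma_v+\langle u,v\rangle=\tau$. The left-hand side equals
$\sum_{u,\tau}g(u,\tau)N(u,\tau)$, and $\sum_\tau N(u,\tau)=|I|$ for
every $u$. For distinct $v,v'\in I$, exactly $q^3$ vectors $u$
satisfy $\langle u,v-v'\rangle=\sigma_{v'}-\sigma_v$. Hence
$\sum_{u,\tau}N(u,\tau)^2=q^4|I|+q^3|I|(|I|-1)$, and so
\[
 \sum_{u,\tau}\Bigl(N(u,\tau)-\frac{|I|}{q}\Bigr)^2
 =\sum_{u,\tau}N(u,\tau)^2-q^3|I|^2\leq q^4|I|.
\]
The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $t=\frac1{10}q^4\log q$. Call a set $\cF$ of triples
\emph{admissible} if $|\cF|\leq t$ and, for each $u\in U$, at most
$q^2$ triples of $\cF$ have first coordinate $u$. A vertex is
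\emph{missed} by $\cF$ if it is neither in the centre nor a leaf of
any block of a triple in $\cF$.

\begin{claim}\label{clm:admissible}
If the colouring has a monochromatic tree partition with at most $t$
trees, then some admissible set misses at most $2t$ vertices.
\end{claim}

\begin{proof}
For each tree with at least three vertices, take the triple given by
Lemma~\ref{lem:support}, and let $\cF$ be the set of these triples.
The trees are disjoint and $|V_u|=q^2$, so at most $q^2$ of them give
a triple with first coordinate $u$. Thus $\cF$ is admissible. Every
missed vertex lies in a tree with at most two vertices.
\end{proof}

Now fix an admissible set $\cF$, before the labels are chosen. Let
$I$ consist of those $v\in U$ that are the first coordinate of at
most $\log q$ triples of $\cF$. Then
\[
 |I|\geq q^4-1-\frac{t}{\log q}\geq\frac45q^4.
\]
For each $v\in I$, Lemma~\ref{lem:sets}(ii) provides $\sigma_v\in\F$
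such that $\sigma_v\notin\tau+H$ whenever $(v,\tau,z)\in\cF$. The
cell $V_{v,\sigma_v}$ is then disjoint from the centres of all blocks
of $\cF$. Define
\[
 g(u,\tau)=|\{z:(u,\tau,z)\in\cF\}|
 \qquad\text{and}\qquad
 D(v)=\sum_{u\in\F^4}g\bigl(u,\sigma_v+\langle u,v\rangle\bigr).
\]

\begin{claim}\label{clm:light}
At least $\frac25q^4$ elements $v\in I$ satisfy
$D(v)\leq\frac25q^3\log q$.
\end{claim}

\begin{proof}
Admissibility gives $\sum g\leq t$ and $g\leq q^2$, and therefore
$\sum g^2\leq q^2t$. Since $t|I|\geq q^8$ for large $q$,
Lemma~\ref{lem:mixing} yields
\[
 \sum_{v\in I}D(v)\leq\frac{t|I|}{q}+q^3\sqrt{t|I|}
 \leq\frac{2t|I|}{q}.
\]
Hence $D(v)\leq4t/q=\frac25q^3\log q$ for at least half of the
elements of $I$.
\end{proof}

\begin{claim}\label{clm:missed}
The probability that $\cF$ misses at most $2t$ vertices is at most
$\exp(-q^{4.2}/20)$.
\end{claim}

\begin{proof}
Let $v$ be as in Claim~\ref{clm:light}, and let
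$y\in V_{v,\sigma_v}$, so that
$\tau_y(u)=\sigma_v+\langle u,v\rangle$. As $y$ lies in no centre of
a block of $\cF$, it is missed unless
$(u,\tau_y(u),\phi_y(u))\in\cF$ for some $u\neq v$. By
\eqref{eq:options}, whatever the earlier labels of $y$ are, this
happens for a given $u$ with probability at most
$g(u,\tau_y(u))/q^3\leq1/2$. Using $1-\xi\geq e^{-2\xi}$ for
$0\leq\xi\leq1/2$, we see that $y$ is missed with probability at
least
\[
 \prod_{u\in U\setminus\{v\}}\Bigl(1-\frac{g(u,\tau_y(u))}{q^3}\Bigr)
 \geq\exp\Bigl(-\frac{2D(v)}{q^3}\Bigr)\geq q^{-0.8}.
\]
There are at least $\frac25q^5$ such vertices $y$. Whether $y$ is
missed depends only on the labels of $y$, so these events are
independent. The number of them that occur has mean
$\mu\geq\frac25q^{4.2}$. By Chernoff's inequality, it is at most
$\mu/2$ with probability at most $e^{-\mu/8}$. Since $\mu/2>2t$ for
large $q$, the claim follows.
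\end{proof}

There are at most $10q^8$ triples, and hence at most
$(10q^8+1)^t=\exp(O(q^4\log^2q))$ admissible sets. By
Claim~\ref{clm:missed} and a union bound, the labels can be chosen so
that every admissible set misses more than $2t$ vertices. By
Claim~\ref{clm:admissible}, every monochromatic tree partition of the
resulting colouring has more than $t$ trees.

Finally, given a large $r$, let $q$ be the largest prime with
$10q^4+q^2\leq r$. The colouring uses at most $r$ colours and has
fewer than $q^6\leq r^{3/2}$ vertices. The prime number theorem gives
$10q^4=(1-o(1))r$, so
\[
 t=\Bigl(\frac1{400}-o(1)\Bigr)r\log r>\frac1{500}r\log r.
 \qedhere
\]
\end{proof}

\section{The upper bounds}\label{sec:upper}

The monochromatic stars at a vertex $x$ cover its neighbourhood, but
they all need $x$. We replace their common centre by disjoint random
sets, one for each colour. Random sets were used as connectors
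in~\cite{HK} and by Censor-Hillel, Ghaffari and Kuhn~\cite{CGK}. The
count in Lemma~\ref{lem:sampling} is in the spirit of the sampling
lemma of Karger, Klein and Tarjan~\cite{KKT}.

\subsection{Construction}

Let $G$ be a nonempty $r$-edge-coloured graph, and let $G_c$ be its
spanning subgraph of colour $c$. Choose a vertex $x$ and a real
number $\rho\in[\frac1{4r},\frac1{2r}]$ uniformly and independently.
Then form disjoint sets $R_1,\ldots,R_r$ as follows. Independently,
each vertex enters exactly one of these sets with probability
$r\rho$, and in that case the set is chosen uniformly. Given $\rho$,
each $R_c$ thus contains the vertices independently with probability
$\rho$.

A \emph{core of colour $c$} is a component of
$G_c[R_c\setminus\{x\}]$ that contains a $G_c$-neighbour of $x$. A
neighbour $y$ of $x$, with $xy$ of colour $c$, is \emph{exposed} if
no component of $G_c[R_c\setminus\{x,y\}]$ contains both a
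$G_c$-neighbour of $x$ and a $G_c$-neighbour of $y$. Let $k$ be the
number of cores and $e$ the number of exposed vertices, both summed
over all colours.

The cores are vertex-disjoint. Take a spanning tree of each core, in
its own colour. Suppose that $y$ is a neighbour of $x$ that lies in
no core and is not exposed, and let $c$ be the colour of $xy$. Then
$y\notin R_c$, as otherwise $y$ would lie in a core. Hence $y$ has a
$G_c$-neighbour in a core of colour $c$, and we attach $y$ to that
neighbour as a leaf. We obtain $k$ disjoint monochromatic trees that
avoid $x$ and cover all but at most $e$ of its neighbours.

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{lemma}\label{lem:sampling}
In the above construction, $\E k\leq2r$ and $\E e\leq8r^2$.
\end{lemma}

\begin{proof}
Fix a colour $c$, and let $n=|V(G)|$. For $v\in V(G)$ and
$R\subseteq V(G)$, let $a(v,R)$ be the number of components of
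$G_c[R\setminus\{v\}]$ that contain a $G_c$-neighbour of $v$. There
are $a(x,R_c)$ cores of colour $c$.

Give the vertices independent uniform times $t_v\in[0,1]$, and put
$Q_p=\{v:t_v<p\}$. Insert the vertices of $Q_{1/(2r)}$ in order of
their times. Inserting $v$ changes the number of components of the
induced subgraph of $G_c$ by $1-a(v,Q_{t_v})$. The final number of
components is nonnegative, so
\[
 \sum_{v\in Q_{1/(2r)}}a(v,Q_{t_v})\leq|Q_{1/(2r)}|.
\]
Conditional on $t_v=p$, the set $Q_{t_v}$ is distributed as
$Q_p\setminus\{v\}$. Taking expectations gives
\[
 \frac1n\sum_{v\in V(G)}\int_0^{1/(2r)}\E\,a(v,Q_p)\,dp
 \leq\frac1{2r}.
\]
Since $\rho$ has density $4r$ on a subinterval of $[0,\frac1{2r}]$,
it follows that $\E\,a(x,R_c)\leq2$.

Let $e_c$ be the number of exposed $G_c$-neighbours of $x$, and
condition on $x$ and $\rho$. If such a neighbour $y$ lies in $R_c$,
then it is the only $G_c$-neighbour of $x$ in its core. Thus at most
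$a(x,R_c)$ exposed $G_c$-neighbours lie in $R_c$. The event that $y$
is exposed is independent of the event $y\in R_c$, and therefore
\[
 \rho\,\E[e_c\mid x,\rho]\leq\E[a(x,R_c)\mid x,\rho].
\]
As $\rho\geq\frac1{4r}$, we obtain $\E e_c\leq8r$. Summing over the
$r$ colours proves both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $G$ be an $r$-edge-coloured graph of independence number at most
$\alpha$. Start with $W=V(G)$ and $L=\varnothing$, and repeat the
following step while $W\neq\varnothing$. Apply the construction to
$G[W]$. By Lemma~\ref{lem:sampling}, some outcome satisfies
$k+e/(8r)\leq3r$. Keep its $k$ trees and the single-vertex tree
$\{x\}$, and add to $L$ the neighbours of $x$ in $W$ that these trees
do not cover. Then delete from $W$ all vertices just covered or added
to $L$.

After each step, $W$ contains neither $x$ nor a neighbour of $x$. The
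vertices $x$ from the different steps thus form an independent set,
so there are at most $\alpha$ steps. At the end we have $K$ disjoint
monochromatic trees covering exactly $V(G)\setminus L$, where
\begin{equation}\label{eq:leftover}
 K+\frac{|L|}{8r}\leq\alpha(3r+1).
\end{equation}

An induced subgraph of $G$ with $m\geq1$ vertices has maximum degree
at least $m/\alpha-1$. It therefore contains a monochromatic star
with at least $1+(m/\alpha-1)/r\geq m/(\alpha r)$ vertices. Remove
such stars from $G[L]$ one at a time, stopping when no vertex remains
or when $\lceil\alpha r\log(8r)\rceil$ stars have been removed. At
most $|L|/(8r)$ vertices remain, and we use them as single-vertex
trees. By \eqref{eq:leftover}, the total number of trees is at most
\[
 \alpha(3r+1)+\alpha r\log(8r)+1\leq\alpha r(\log r+7).
 \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
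Apply the construction to $K_n$. By Lemma~\ref{lem:sampling} and
Markov's inequality, $k>3r$ with probability at most $2/3$, and
$e>32r^2$ with probability at most $1/4$. Given $\rho$, the size of
$R_1\cup\cdots\cup R_r$ is binomial with mean at most $n/2$. By
Chebyshev's inequality, it exceeds $3n/4$ with probability at most
$4/n<1/12$. Fix an outcome in which none of these three events
occurs.

Let $L$ be the set of vertices not covered by the $k$ trees, and let
$B$ be the set of vertices that were attached to cores as leaves.
Every vertex other than $x$ is a neighbour of $x$, so
$|L|\leq32r^2+1\leq33r^2$. Since $n\geq10^5r^7$,
\[
 |B|\geq\frac n4-33r^2>\frac r2(33r^2)^3\geq\frac r2|L|^3.
\]

Call a pair of vertices of $L$ \emph{poor in colour $c$} if it has
fewer than $|L|$ common neighbours of colour $c$ in $B$. Summing over
all pairs and colours, at most $r\binom{|L|}2|L|<|B|$ vertices of $B$
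are joined in some colour $c$ to both vertices of a pair that is poor
in colour $c$. Choose $b\in B$ that is not one of these vertices, and
let $L_c$ be the set of its neighbours of colour $c$ in $L$. The sets
$L_1,\ldots,L_r$ partition $L$, and any two vertices of $L_c$ have at
least $|L|$ common neighbours of colour $c$ in $B$.

Order each nonempty $L_c$, and join each two consecutive vertices
through such a common neighbour. Fewer than $|L|$ common neighbours
are needed in total, so they can be chosen to be distinct. This gives
at most $r$ disjoint monochromatic paths in $L\cup B$ that cover $L$.
Delete the vertices of $B$ used by these paths from the original $k$
trees, in which they are leaves outside the cores. The remaining
trees and the paths form a monochromatic tree partition with at most
$k+r\leq4r$ trees.
\end{proof}

\section*{Declaration on the Use of Generative AI}
The results and the text of this paper were produced by an AI
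language model. The proofs have not been refereed or formally
verified.

\end{document}
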